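# Gaussian domination without reflection positivity, and continuity of the Ising phase transition on transient graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the spontaneous magnetization of the ferromagnetic Ising model vanishes at the critical point whenever the interaction is quasi-transitive and generates a transient random walk. This covers every irreducible, summable, translation-invariant interaction on $\mathbb Z^d$ with $d\ge3$, and every transient quasi-transitive graph, unimodular or not. The main tool is a Gaussian domination inequality valid for every Ising ferromagnet, with no symmetry assumption. We also obtain power-law bounds at criticality and prove that the critical temperature is local on transient transitive graphs.

## 1. Introduction

### Setting

A *periodic ferromagnet* is a countably infinite set $V$ with couplings $J_{xy}=J_{yx}\ge0$, $J_{xx}=0$, such that:

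- the graph $\{xy:J_{xy}>0\}$ is connected;
- $|J|:=\sup_x\sum_yJ_{xy}<\infty$;
- the group of bijections of $V$ preserving $J$ has finitely many orbits.

It is *transient* if the random walk with transition probabilities proportional to $J_{xy}$ is transient. A connected, locally finite, quasi-transitive graph is the case $J_{xy}=\mathbf 1_{x\sim y}$. Put
$$J(\partial\Lambda)=\sum_{x\in\Lambda,\,y\notin\Lambda}J_{xy},\qquad \iota=\inf_{0<|\Lambda|<\infty}\frac{J(\partial\Lambda)}{|\Lambda|}.$$
The ferromagnet is *amenable* if $\iota=0$. For $a>0$, let $E_a$ be the bounded-degree graph on $V$ with edges $\{xy:J_{xy}\ge a\}$.

For a finite set $\Lambda$, couplings $K_{xy}\ge0$ and fields $H_x\ge0$, let $\langle\cdot\rangle_{\Lambda,H}$ be the probability measure on $\{\pm1\}^\Lambda$ with weights
$$\exp\Big(\sum_{\{x,y\}\subset\Lambda}K_{xy}\sigma_x\sigma_y+\sum_{x\in\Lambda}H_x\sigma_x\Big).$$
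When $\Lambda\subset V$ we always take $K=\beta J$. The plus boundary condition corresponds to $H^{\Lambda,h}_x=h+\beta\sum_{y\notin\Lambda}J_{xy}$, and its limit as $\Lambda\uparrow V$ is denoted by $\langle\cdot\rangle_{\beta,h}$. Set
$$m_x(\beta,h)=\langle\sigma_x\rangle_{\beta,h},\qquad m(\beta,h)=\min_xm_x(\beta,h),\qquad \beta_c=\inf\{\beta:m(\beta,0)>0\}.$$
The transition is *continuous* if $m_x(\beta_c,0)=0$ for all $x$. Equivalently, there is a unique Gibbs state at $\beta_c$.

### Previous results

Continuity is expected on every quasi-transitive graph with $\beta_c<\infty$. The main known cases are:

- the square lattice (Yang [Yan]) and all planar biperiodic graphs (Duminil-Copin and Lis [DL]);
- nearest-neighbour $\mathbb Z^d$ with $d\ge4$ (Aizenman and Fernández [AF]);
- nearest-neighbour $\mathbb Z^3$, and transient *reflection positive* interactions on $\mathbb Z^d$ (Aizenman, Duminil-Copin and Sidoravicius [ADS]);
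- sufficiently spread-out interactions with $d>4$, through the lace expansion (Sakai [Sak]);
- amenable graphs of exponential growth (Raoufi [Rao]);
- unimodular nonamenable transitive graphs, with power-law bounds (Hutchcroft [Hut]).

Pei [Pei] recently proved power-law bounds for nearest-neighbour $\mathbb Z^3$.

The three-dimensional results rest on the infrared bound of Fröhlich, Simon and Spencer [FSS], and hence on reflection positivity. To my knowledge, continuity was open for general finite-range interactions on $\mathbb Z^3$, for the Heisenberg group, and for general graphs that have intermediate growth or are nonunimodular.

### Results

**Theorem 1 (continuity).** *Every transient periodic ferromagnet has $\beta_c<\infty$ and $m_x(\beta_c,0)=0$ for all $x$.*

This removes reflection positivity from the theorem of [ADS]. It applies to all periodic ferromagnets on $\mathbb Z^d$, $d\ge3$, that are translation invariant. It also applies for $d=1,2$ when $J_{xy}\ge c|x-y|^{-d-\alpha}$ with $0<\alpha<d$.

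The key input is the following inequality. Add to $\Lambda$ a ghost vertex $\mathfrak g$, with $\sigma_{\mathfrak g}=1$ and $K_{x\mathfrak g}=H_x$.

**Theorem 2 (Gaussian domination).** *Let $\Lambda$ be any finite set, let $K,H\ge0$, and put $\mu_x=\langle\sigma_x\rangle_{\Lambda,H}$. Orient each pair $xy\subset\Lambda\cup\{\mathfrak g\}$ with $K_{xy}>0$, and assign it a real number $t_{xy}$. Then*
$$\Big\langle\exp\sum_{xy}t_{xy}(\mu_y\sigma_x-\mu_x\sigma_y)\Big\rangle_{\Lambda,H}\le\exp\sum_{xy}\frac{t_{xy}^2}{K_{xy}}.$$

The classical form of Gaussian domination has no factors $\mu$, and it fails on general graphs [Han]. Theorem 2 is empty when the magnetization vanishes. It is effective when the magnetization is bounded below, which is the situation a discontinuous transition would produce.

**Theorem 3 (power laws).**

*(a) Suppose that a periodic ferromagnet is amenable and that some $E_a$ is connected and transient. Then for all $x$ and all $\beta,h\ge0$,*
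$$m_x(\beta,h)\le C\big(h+(\beta-\beta_c)_+\big)^{1/96}.$$

*(b) Every translation-invariant periodic ferromagnet on $\mathbb Z^d$, $d\ge3$, satisfies (a). Moreover, with $\Lambda_n=\{-n,\dots,n\}^d$,*
$$\frac1{|\Lambda_n|^2}\sum_{x,y\in\Lambda_n}\langle\sigma_x\sigma_y\rangle_{\beta_c,0}\le Cn^{-(d-2)/2}.$$

Transitive graphs $G_n$ *converge locally* to a transitive graph $G$ if, for every $R$, their rooted balls of radius $R$ are isomorphic to that of $G$ for all large $n$.

**Theorem 4 (locality).** *If transient transitive graphs $G_n$ converge locally to $G$, then $\beta_c(G_n)\to\beta_c(G)$.*

For transient graphs, this is the Ising analogue of Schramm's locality conjecture, which Easo and Hutchcroft [EH] proved for Bernoulli percolation.

**What is not proved.** Transience cannot simply be dropped from Theorem 1, since the transition for $J_{xy}=|x-y|^{-2}$ on $\mathbb Z$ is discontinuous [ACCN]. A recurrent quasi-transitive graph with $\beta_c<\infty$ is quasi-isometric to $\mathbb Z^2$, so these are the only graphs outside Theorem 1. The planar biperiodic ones are covered by [DL]. The others, such as slabs, are not treated here.

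### Method

The proof in [DL] orients the double random current and uses planarity to turn the resulting flow into a height function. We also orient two replicas, on an arbitrary graph. We use only that the characteristic function of the flow is bounded by one.

This combines two classical ideas: two Ising models form a four-state clock model [Suz], and such models satisfy a diamagnetic inequality [BFS]. Averaging out one replica gives Theorem 2.

Two double-current arguments then give continuity, one for small $\iota$ (Section 5) and one for $\iota>0$ (Section 6). The first uses an inequality of Lebowitz [Leb] and the Aizenman–Kesten–Newman argument [AKN]. The idea of running that argument conditionally on a random environment is due to Hutchcroft [Hut].

## 2. Standard facts

**Correlation inequalities.** Write $\sigma_A=\prod_{x\in A}\sigma_x$. Griffiths' inequalities state that $\langle\sigma_A\rangle\ge0$ and $\langle\sigma_A\sigma_B\rangle\ge\langle\sigma_A\rangle\langle\sigma_B\rangle$; see [FV]. Thus correlations increase with $K$ and $H$, and plus correlations decrease with $\Lambda$.

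The GHS inequality [GHS] states that the covariance $\langle\sigma_x;\sigma_y\rangle_{\Lambda,H}$ is non-increasing in each $H_z$. So magnetizations are concave along nonnegative directions of $H$. In particular,
$$\langle\sigma_x\rangle_{\Lambda,2H}\le2\langle\sigma_x\rangle_{\Lambda,H}.\tag{1}$$
GHS also gives $\langle\sigma_z;\sigma_x\sigma_y\rangle\le\langle\sigma_z;\sigma_x\rangle+\langle\sigma_z;\sigma_y\rangle$. Hence $\partial_\beta\langle\sigma_z\rangle\le|J|\,\partial_h\langle\sigma_z\rangle$ in finite volume with plus boundary condition. Integrating and passing to the limit,
$$m_x(\beta+t,h)\le m_x(\beta,h+|J|t),\qquad t\ge0.\tag{2}$$

The function $m_x(\beta,\cdot)$ is concave, increasing, and a decreasing limit of continuous functions. It is therefore continuous on $[0,\infty)$, and it tends to $1$. Consequently,
$$m(\beta,0)=0\quad\Longrightarrow\quad m(\beta,\cdot)\text{ takes every value in }(0,1).\tag{3}$$

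The mean-field bound gives $\beta_c\ge1/|J|$. Put $\beta_0=1/(2|J|)$. By Griffiths' inequalities, $m_x\ge m_y\prod_{e\in\gamma}\tanh(\beta J_e)$ for any path $\gamma$ from $x$ to $y$. Since there are finitely many orbits, there is $\kappa\ge1$ with
$$m_x(\beta,h)\le\kappa\,m(\beta,h)\qquad(x\in V,\ \beta\ge\beta_0,\ h\ge0).\tag{4}$$
In the transitive case $\kappa=1$.

**The Green function.** Assume transience. Let $p_n$ be the transition probabilities of the walk, $\pi(x)=\sum_yJ_{xy}$, and $g(x,y)=\sum_np_n(x,y)/\pi(y)$. Let $\mathcal E(u)=\sum_{\{x,y\}}J_{xy}(u_x-u_y)^2$. For finitely supported $f$,
$$\mathcal G(f):=\sum_{x,y}f_xg(x,y)f_y=\sup_u\Big(2\sum_xf_xu_x-\mathcal E(u)\Big),\tag{5}$$
where the supremum is over finitely supported $u$.

By reversibility, the quadratic form in (5) evaluated at $p_n(o,\cdot)$ equals $\sum_{k\ge2n}p_k(o,o)/\pi(o)$, which tends to $0$. Restricting $p_n(o,\cdot)$ to a finite set of mass at least $1/2$ and normalizing multiplies the form by at most $4$. Hence
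$$\inf\{\mathcal G(f):f\text{ a finitely supported probability vector}\}=0.\tag{6}$$

**Geometry.** The following facts are used only for Theorems 3 and 4. On a transient quasi-transitive graph, the theorems of Gromov, Trofimov and Varopoulos (see [Woe]) give
$$|B_r(x)|\ge r^3/C,\qquad p_n(x,y)\le Cn^{-3/2}.$$
For transitive graphs, $C$ can be chosen to depend only on the degree. Indeed, by [TT, Corollary 1.5] there is a universal $C$ such that $|B_r|\le r^3/C$ at a single scale $r\ge C$ forces at most quadratic growth, and hence recurrence. The volume bound gives the isoperimetric inequality $|\partial S|\ge c|S|^{2/3}$ and then the bound on $p_n$, with constants depending only on the degree [SC, LP].

If $f_r$ is the uniform probability vector on a ball $B_r$, it follows that
$$\mathcal G(f_r)\le\sum_{n\ge0}\min\big(|B_r|^{-1},Cn^{-3/2}\big)\le C'/r.\tag{7}$$

## 3. Gaussian domination

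**Proof of Theorem 2.** Let $\sigma,\sigma'$ be independent samples from $\langle\cdot\rangle_{\Lambda,H}$, and put
$$z_x=\frac{\sigma_x+i\sigma'_x}{1+i}\in\{1,i,-1,-i\}.$$
Then $z_{\mathfrak g}=1$ and
$$2\bar z_xz_y=(\sigma_x\sigma_y+\sigma'_x\sigma'_y)+i(\sigma_x\sigma'_y-\sigma'_x\sigma_y).$$
For complex weights $w$ on the oriented pairs, define the positive number
$$Z(w)=\sum_z\exp\sum_{xy}\big(w_{xy}\bar z_xz_y+\bar w_{xy}z_x\bar z_y\big).$$
With $w_{xy}=K_{xy}-it_{xy}$ we have
$$\mathbb E\exp\sum_{xy}t_{xy}(\sigma_x\sigma'_y-\sigma'_x\sigma_y)=\frac{Z(w)}{Z(K)}.$$

Expand $Z(w)$ as a power series in the variables $w_{xy}$ and $\bar w_{xy}$. The sum of $\zeta^j\bar\zeta^k$ over the fourth roots of unity $\zeta$ is $0$ or $4$, so all coefficients are nonnegative. Therefore $Z(w)\le Z(|w|)$. Since $\operatorname{Re}\bar z_xz_y\le1$,
$$\frac{Z(|w|)}{Z(K)}\le\exp\sum_{xy}2\Big(\sqrt{K_{xy}^2+t_{xy}^2}-K_{xy}\Big)\le\exp\sum_{xy}\frac{t_{xy}^2}{K_{xy}}.$$
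Finally, $\mathbb E[\sigma_x\sigma'_y-\sigma'_x\sigma_y\mid\sigma]=\mu_y\sigma_x-\mu_x\sigma_y$. Jensen's inequality completes the proof. ∎

From now on $(V,J)$ is a transient periodic ferromagnet.

**Corollary 5.** *Let $\Lambda\subset V$ be finite and $H\ge H^{\Lambda,0}$. Suppose that $\mu_x=\langle\sigma_x\rangle_{\Lambda,H}\ge\varepsilon>0$ for all $x\in\Lambda$. Then for every real $f$ supported in $\Lambda$,*
$$\Big\langle\exp\sum_xf_x\Big(\frac{\sigma_x}{\mu_x}-1\Big)\Big\rangle_{\Lambda,H}\le\exp\frac{\mathcal G(f)}{\beta\varepsilon^4}.$$
*In particular, $\sum_xf_x\sigma_x/\mu_x$ has variance at most $2\mathcal G(f)/(\beta\varepsilon^4)$.*

*Proof.* Let $u$ vanish outside $\Lambda$ and solve $\sum_yJ_{xy}(u_x-u_y)=f_x$ for $x\in\Lambda$. Then $\mathcal E(u)=\sum f_xu_x$, so $\mathcal E(u)\le\mathcal G(f)$ by (5).

Put $J_{x\mathfrak g}=\sum_{y\notin\Lambda}J_{xy}$ and $u_{\mathfrak g}=0$, so that $K\ge\beta J$ on all pairs in $\Lambda\cup\{\mathfrak g\}$. Choose
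$$t_{xy}=\frac{J_{xy}(u_x-u_y)}{\mu_x\mu_y}.$$
The function $s_x=\sigma_x/\mu_x-1$ vanishes at $\mathfrak g$. Summation by parts gives
$$\sum_{xy}t_{xy}(\mu_y\sigma_x-\mu_x\sigma_y)=\sum_{xy}J_{xy}(u_x-u_y)(s_x-s_y)=\sum_xf_xs_x.$$
Also $\sum t_{xy}^2/K_{xy}\le\mathcal E(u)/(\beta\varepsilon^4)$. Theorem 2 gives the first claim, and expanding to second order in $f$ gives the second. ∎

**Corollary 6.** *Suppose that $\beta\ge\beta_0$ and $m(\beta,0)=0$. For every finitely supported probability vector $f$ and every $s\in(0,1)$,*
$$\sum_{x,y}f_xf_y\langle\sigma_x\sigma_y\rangle_{\beta,0}\le\kappa^2\Big(s^2+\frac{2\mathcal G(f)}{\beta s^2}\Big).\tag{8}$$
*Moreover, $\beta_c\le\beta_1:=8\kappa^4\min_og(o,o)$.*

*Proof.* By (3), choose $h$ with $m(\beta,h)=s$. Griffiths' inequalities and (4) bound the left side of (8) by
$$\kappa^2s^2\Big\langle\Big(\sum_x\frac{f_x\sigma_x}{m_x(\beta,h)}\Big)^2\Big\rangle_{\beta,h}.$$
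The inner sum has mean $1$. Its variance is at most $2\mathcal G(f)/(\beta s^4)$, by Corollary 5 with $H=H^{\Lambda,h}$ and $\Lambda\uparrow V$. This proves (8).

Taking $f=\delta_o$ and $s^2=1/(2\kappa^2)$ gives $\beta\le8\kappa^4g(o,o)$ for every $\beta\in[\beta_0,\beta_c)$. ∎

Inequality (8) rules out long-range order in the limit $\beta\uparrow\beta_c$. To control the plus state at $\beta_c$, we will show that $m(\beta,h)\to0$ as $h\to0$, uniformly in $\beta<\beta_c$.

In Sections 4–6 we assume $\beta_0\le\beta<\beta_c$. Constants do not depend on $\beta$, the fields, or $\Lambda$.

## 4. Double currents

Fix a finite $\Lambda\subset V$ and fields $H^1\ge H^2\ge0$. Consider the following edges on $\Lambda\cup\{\mathfrak g\}$:

- *inner* edges $xy\subset\Lambda$, of weight $K_e=\beta J_{xy}$;
- for each $x$, a *common* edge $x\mathfrak g$, of weight $K_e=H^2_x$;
- for each $x$, an *extra* edge $x\mathfrak g$, of weight $K_e=H^1_x-H^2_x$.

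A current $\mathbf n$ assigns a nonnegative integer to each edge and has weight $\prod_eK_e^{\mathbf n_e}/\mathbf n_e!$. Its sources are the vertices of $\Lambda$ with odd total current.

Let $\mathbf W^{A,B}$ be the measure given by the product of weights on pairs $(\mathbf n_1,\mathbf n_2)$ with source sets $A,B$, where $\mathbf n_2$ vanishes on extra edges. We normalize all these measures by the total weight for $A=B=\emptyset$. The random current expansion says that $\mathbf W^{A,B}$ has total mass
$$\langle\sigma_A\rangle_1\langle\sigma_B\rangle_2\le1,\qquad\text{where }\langle\cdot\rangle_j=\langle\cdot\rangle_{\Lambda,H^j}.$$
Write $\mathbf W^A=\mathbf W^{A,\emptyset}$.

An edge is *open* if $\mathbf n_1+\mathbf n_2>0$ on it. The symbol $\leftrightarrow$ and the word *component* refer to open inner and common edges; extra edges are not used. Let $\mathcal F_B$ be the event that every component not containing $\mathfrak g$ meets $B$ in an even number of vertices. We need three standard properties.

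**Switching** [GHS, Aiz]. For any bounded function $\Phi$ of $\mathbf n_1+\mathbf n_2$,
$$\mathbf W^{A,B}[\Phi]=\mathbf W^{A\triangle B}[\Phi\,\mathbf 1_{\mathcal F_B}].\tag{9}$$
This is the usual switching lemma, applied with the current on the extra edges held fixed. The events $\mathcal F_A$ and $\mathcal F_B$ coincide on $\mathcal F_{A\triangle B}$, so (9) gives Lebowitz's inequality [Leb]:
$$\big|\langle\sigma_A\rangle_1\langle\sigma_B\rangle_2-\langle\sigma_B\rangle_1\langle\sigma_A\rangle_2\big|\le\mathbf W^{A\triangle B}[\mathcal F_{A\triangle B}^c]=\langle\sigma_A\sigma_B\rangle_1-\langle\sigma_A\sigma_B\rangle_2.\tag{10}$$

**Removing a path.** Let $\gamma$ be a self-avoiding path with at least one edge, $\partial\gamma$ its set of endpoints in $\Lambda$, and $K(\gamma)=\prod_{e\in\gamma}K_e$. Subtracting one from $\mathbf n_1$ along $\gamma$ shows that, for any decreasing event $\mathcal D$,
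$$\mathbf W^A[\mathbf n_1\ge1\text{ on }\gamma,\ \mathcal D]\le K(\gamma)\,\mathbf W^{A\triangle\partial\gamma}[\mathcal D].\tag{11}$$

**An independent part.** Fix $a>0$, let $F$ be the set of edges of $E_a$ inside $\Lambda$, and put $p=1-1/\cosh(\beta_0a)$. Given the parities of $\mathbf n_1$, its values are independent, and an even edge of $F$ is nonzero with probability $1-1/\cosh K_e\ge p$. So, under the normalized measure $\mathbf W^A$, the set of open edges can be realized as
$$\eta\cup\xi.\tag{12}$$
Here $\eta$ contains the odd edges of $\mathbf n_1$, and $\xi$ is Bernoulli($p$) percolation on $F$, independent of the pair consisting of $\eta$ and these odd edges.

## 5. Small isoperimetric constant

Let $D=\lceil|J|/a\rceil$, which bounds the degrees in $E_a$. In this section, *clusters* use only inner edges, and $\mathcal C_x$ is the cluster of $x$. The first lemma is a finite-graph form of the two-ghost inequality [AKN, Hut].

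**Lemma 7.** *Fix any set $\eta$ of inner edges, and let $\xi$ be Bernoulli($p$) percolation on $F$. The expected number of edges of $F$ joining two distinct clusters of $\eta\cup\xi$, each with at least $n$ vertices, is at most $C(D,p)|\Lambda|/\sqrt n$.*

*Proof.* Colour vertices green independently with probability $1/n$, and call a cluster green if it contains a green vertex. Let $N$ count the edges of $F$ joining distinct green clusters. A cluster with at least $n$ vertices is green with probability at least $1/2$, so the expectation in the lemma is at most $4\,\mathbb EN$.

For $S\subset\Lambda$ put $X(S)=\sum_{e\in F,\,e\cap S\ne\emptyset}(\xi_e-p)$. If $U$ is the union of the green clusters, then
$$\sum_{\mathcal C\text{ green}}X(\mathcal C)-X(U)=-pN.$$
Whether $e$ meets $U$ does not depend on $\xi_e$, so $\mathbb EX(U)=0$. Hence
$$p\,\mathbb EN\le\mathbb E\sum_{\mathcal C}|X(\mathcal C)|\min\Big(1,\frac{|\mathcal C|}n\Big)=\sum_{x\in\Lambda}\mathbb E\frac{|X(\mathcal C_x)|}{\max(|\mathcal C_x|,n)}.$$

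Explore $\mathcal C_x$ by revealing, one at a time, the values of $\xi$ on the edges of $F$ that meet it. This exhibits $X(\mathcal C_x)$ as the final value of a martingale with increments bounded by $1$ and at most $D|\mathcal C_x|$ steps. Stopping after $Dk$ steps gives
$$\mathbb E\big[|X(\mathcal C_x)|;\ |\mathcal C_x|\le k\big]\le\sqrt{Dk}.$$
Summing over the dyadic scales $k=2^jn$ gives $p\,\mathbb EN\le6|\Lambda|\sqrt{D/n}$. ∎

**Lemma 8.** *For any $H\ge0$, with $\bar H=|\Lambda|^{-1}\sum_xH_x$,*
$$\sum_{xy\in F}\big(\langle\sigma_x\sigma_y\rangle_{\Lambda,H}-\langle\sigma_x\sigma_y\rangle_{\Lambda,0}\big)\le C(D,p)\,|\Lambda|\,\bar H^{1/12}.$$

*Proof.* We may assume $0<\bar H\le1$. Use double currents with $H^1=2H$ and $H^2=H$. By (9),
$$\Delta_{xy}:=\langle\sigma_x\sigma_y\rangle_1-\langle\sigma_x\sigma_y\rangle_2=\mathbf W^{\{x,y\}}[\mathcal F_{\{x,y\}}^c]\le\mathbf W^{\{x,y\}}[\mathcal C_x\ne\mathcal C_y].$$

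We remove the two sources one at a time. Call a cluster *marked* if it is incident to an open common or extra edge. Let $A\subset\{y\}$, and let $\mathcal A$ be either the sure event or the event that $\mathcal C_y$ is marked. For $S\subset\Lambda$ with $y\in S$ and $x\notin S$, put
$$b(S)=\mathbf W^A[\mathcal C_y=S,\ \mathcal A],\qquad v(S)=\langle\sigma_x\rangle_{\Lambda\setminus S,2H}.$$
On $\{\mathcal C_y=S\}$, no inner edge between $S$ and $\Lambda\setminus S$ is open, so the sums over currents factorize. This gives
$$\mathbf W^{A\cup\{x\}}[\mathcal C_y=S,\ \mathcal A]=b(S)v(S).$$
By (9) in $\Lambda\setminus S$ and (1), it also gives
$$\mathbf W^A[\mathcal C_y=S,\ \mathcal A,\ \mathcal C_x\text{ marked}]\ge b(S)\,v(S)\,\langle\sigma_x\rangle_{\Lambda\setminus S,H}\ge\tfrac12b(S)v(S)^2.$$
Since $\sum_Sb(S)\le1$, the Cauchy–Schwarz inequality yields
$$\mathbf W^{A\cup\{x\}}[\mathcal C_x\ne\mathcal C_y,\ \mathcal A]^2\le2\,\mathbf W^A[\mathcal C_x\ne\mathcal C_y,\ \mathcal A,\ \mathcal C_x\text{ marked}].$$
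Apply this with $A=\{y\}$, and then with $A=\emptyset$ and the roles of $x,y$ exchanged. We obtain
$$\Delta_{xy}^4\le8\,\mathbf W^\emptyset[\mathcal C_x\ne\mathcal C_y,\text{ both marked}].$$

Under the probability measure $\mathbf W^\emptyset$, the expected current between $z$ and $\mathfrak g$ is $2H_z\langle\sigma_z\rangle_1+H_z\langle\sigma_z\rangle_2\le3H_z$. So the expected number of vertices in marked clusters of size less than $n$ is at most $3n\bar H|\Lambda|$. Together with (12) and Lemma 7, this gives
$$\sum_{xy\in F}\Delta_{xy}^4\le C|\Lambda|\big(n\bar H+n^{-1/2}\big).$$
Take $n=\lceil\bar H^{-2/3}\rceil$. Hölder's inequality gives $\sum_F\Delta_{xy}\le C|\Lambda|\bar H^{1/12}$. Apply this bound to the fields $2^{-j}H$, $j\ge1$, and sum over $j$. ∎

Choose $a_0>0$ and $\ell\ge0$ so that every ball of radius $\ell$ in $E_{a_0}$ meets every orbit. For a transitive graph take $a_0=1$ and $\ell=0$.

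**Proposition 9.** *Let $a\le a_0$, and let $f$ be a probability vector whose support has diameter at most $R<\infty$ in the graph distance of $E_a$. For all $h>0$,*
$$m(\beta,h)^4\le C\,\mathcal G(f)+C_a\,R\,(h+\iota)^{1/12}.\tag{13}$$
*Here $C$ depends only on $\kappa$ and $|J|$, and $C_a$ depends only on $a,\ell,|J|,\beta_1$.*

*Proof.* For $e=xy\in E_a$, put $\delta_e=\langle\sigma_x\sigma_y\rangle_{\beta,h}-\langle\sigma_x\sigma_y\rangle_{\beta,0}\in[0,1]$. If $e\subset\Lambda$, then
$$\delta_e\le\langle\sigma_x\sigma_y\rangle_{\Lambda,H^{\Lambda,h}}-\langle\sigma_x\sigma_y\rangle_{\Lambda,0}.$$
Every ball $B_{\ell+1}(z)$ of $E_a$ contains an image of $e$ under an automorphism. If $N$ bounds the size of these balls, at most $NJ(\partial\Lambda)/a$ vertices $z\in\Lambda$ have $B_{\ell+1}(z)\not\subset\Lambda$. Summing over $z\in\Lambda$ and using Lemma 8,
$$\delta_e\le\frac N{|\Lambda|}\sum_{e'\in F}\delta_{e'}+\frac{NJ(\partial\Lambda)}{a|\Lambda|}\le CN\Big(h+\beta\frac{J(\partial\Lambda)}{|\Lambda|}\Big)^{1/12}+\frac{NJ(\partial\Lambda)}{a|\Lambda|}.$$
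Take the infimum over $\Lambda$. Since $\iota\le|J|$ and $\beta\le\beta_1$,
$$\delta:=\max_{e\in E_a}\delta_e\le C_a(h+\iota)^{1/12}.$$

Write $m=m(\beta,h)$, fix $x$, and put
$$\rho(y)=\frac{\langle\sigma_x\sigma_y\rangle_{\beta,0}}{\langle\sigma_x\sigma_y\rangle_{\beta,h}}.$$
The denominator is at least $m^2$. Inequality (10) passes to the infinite-volume plus states. With $A=\{x\}\triangle\{y\}$ and $B=\{x\}\triangle\{z\}$, it gives $|\rho(y)-\rho(z)|\le\delta/m^4$ for $yz\in E_a$. Since $\rho(x)=1$, all $x,y$ in the support of $f$ satisfy
$$\langle\sigma_x\sigma_y\rangle_{\beta,0}\ge m^2-R\delta/m^2.$$
Comparing with (8) for $s=m/(2\kappa)$ gives
$$\tfrac34m^4\le8\kappa^4\mathcal G(f)/\beta+R\delta,$$
which proves (13). ∎

## 6. Positive isoperimetric constant

Assume $\iota>0$. Cheeger's inequality states that $\mathcal E(u)\ge\lambda\sum u_x^2$ with $\lambda=\iota^2/(2|J|)$. By (5),
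$$\mathcal G(f)\le\lambda^{-1}\sum_xf_x^2.\tag{14}$$

We first show that large sets are very likely to be connected to the ghost.

**Lemma 10.** *Let $H^1\ge H^2\ge H^{\Lambda,0}$, and suppose that $\langle\sigma_x\rangle_2\ge\varepsilon$ on $\Lambda$. Put $c=\lambda\beta_0\varepsilon^8/16$. For all $A,S\subset\Lambda$,*
$$\mathbf W^A[S\not\leftrightarrow\mathfrak g]\le4e^{-c|S|}.$$

*Proof.* Give sign $+1$ to the component of $\mathfrak g$, and independent uniform signs to the other components. Call the resulting spins $\tau$. Let $\sigma,\sigma'$ be independent samples from $\langle\cdot\rangle_1$ and $\langle\cdot\rangle_2$. By (9), for every $B\subset\Lambda$,
$$\mathbf W^A[\tau_B]=\mathbf W^A[\mathcal F_B]=\langle\sigma_A\sigma_B\rangle_1\langle\sigma_B\rangle_2=\mathbb E[\sigma_A(\sigma\sigma')_B].$$
By linearity, $\mathbf W^A[\Phi(\tau)]=\mathbb E[\sigma_A\Phi(\sigma\sigma')]$ for every function $\Phi$. Given currents with $S\not\leftrightarrow\mathfrak g$, the sum $\sum_{x\in S}\tau_x$ is symmetric. Hence
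$$\mathbf W^A[S\not\leftrightarrow\mathfrak g]\le2\,\mathbb P\Big[\sum_{x\in S}\sigma_x\sigma'_x\le0\Big].$$

Let $\mu_x,\mu'_x\ge\varepsilon$ be the means of $\sigma_x,\sigma'_x$, and write
$$\sum_S\sigma_x\sigma'_x=\sum_S\sigma'_x(\sigma_x-\mu_x)+\sum_S\mu_x(\sigma'_x-\mu'_x)+\sum_S\mu_x\mu'_x.$$
The last sum is at least $\varepsilon^2|S|$. Let $Y$ be either of the first two sums. Corollary 5 and (14), applied conditionally on $\sigma'$ for the first sum, give
$$\mathbb Ee^{tY}\le\exp\frac{t^2|S|}{\lambda\beta\varepsilon^4}\qquad(t\in\mathbb R).$$
Thus $\mathbb P[Y\le-\varepsilon^2|S|/2]\le e^{-c|S|}$, and the lemma follows. ∎

Choose $a$ so that $\sum_{y:J_{xy}<a}J_{xy}\le\iota/2$ for every $x$; for a graph take $a=1$. Let $B_r(U)$ be the $r$-neighbourhood of $U$ in $E_a$. The edges of $E_a$ leaving a finite set $U$ have total coupling at least $\iota|U|/2$. Therefore
$$|B_r(U)|\ge\alpha^r|U|,\qquad\alpha=1+\frac{\iota}{2|J|}.\tag{15}$$

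**Proposition 11.** *For every $\varepsilon\in(0,1/2)$ there is $h_1>0$ such that $m(\beta,h_1)\le2\varepsilon$ for all $\beta\in[\beta_0,\beta_c)$. The number $h_1$ depends only on $\varepsilon,a,|J|,\beta_1$ and a positive lower bound for $\iota$.*

*Proof.* We first fix the constants. Let $L=\max(1,\beta_1|J|)$, and take $c$ from Lemma 10. Choose $r$ with $c\alpha^r/2\ge\log(4L)$. Let $N=(D+1)^{2r}$, which bounds $|B_{2r}(x)|$, and let $q=p^{N^2}$. Choose first $n$ and then $h_1$ so that
$$h_1nL^n+8\cdot2^{-n}+N(1-q)^{n/(2N)}\le\varepsilon.\tag{16}$$

Suppose that $m(\beta,h_1)>2\varepsilon$. By (3), there are $h\in(0,h_1)$ and $o\in V$ with $m_o(\beta,h)=m(\beta,h)=\varepsilon$. Take a finite $\Lambda\ni o$, and put $H^1=H^{\Lambda,h_1}$ and $H^2=H^{\Lambda,h}$. Lemma 10 applies to these fields, and (9) gives
$$\langle\sigma_o\rangle_1-\langle\sigma_o\rangle_2=\mathbf W^{\{o\}}[o\not\leftrightarrow\mathfrak g].$$

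The odd edges of $\mathbf n_1$ contain a self-avoiding path from $o$ to $\mathfrak g$. Select one by a rule depending only on these odd edges. If $o\not\leftrightarrow\mathfrak g$, its last edge is an extra edge. Note that the sum of $K(\gamma)$ over all $k$-step paths in $V$ starting at $o$ is at most $L^k$. We cover the event $\{o\not\leftrightarrow\mathfrak g\}$ by four cases.

*Case 1: the path has fewer than $n$ inner edges.* Extra edges have weight at most $h_1$. By (11), this case has mass at most $h_1nL^n$.

In the remaining cases, let $\gamma$ consist of the first $n$ edges of the path.

*Case 2: $B_r(\gamma)\not\subset\Lambda$.* By (11), the mass is at most the sum of $K(\gamma)$ over such $n$-step paths. This tends to $0$ as $\Lambda\uparrow V$, by dominated convergence.

*Case 3: $B_r(\gamma)\subset\Lambda$, and at least $n/2$ vertices $x$ of $\gamma$ have $B_r(x)\not\leftrightarrow\mathfrak g$.* Sum over $\gamma$ and over the set $U$ of these vertices. The event $B_r(U)\not\leftrightarrow\mathfrak g$ is decreasing. By (11), Lemma 10 and (15), the mass is at most
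$$L^n\,2^{n+1}\cdot4e^{-c\alpha^rn/2}\le8\cdot2^{-n}.$$

*Case 4: $B_r(\gamma)\subset\Lambda$, and at least $n/2$ vertices $x$ of $\gamma$ have $B_r(x)\leftrightarrow\mathfrak g$.* Use (12), and condition on $\eta$ and the odd edges of $\mathbf n_1$. This fixes $\gamma$ and makes it open. By greedy colouring, split its vertices into $N$ classes so that the balls $B_r(x)$ in each class are disjoint. In some class, at least $n/(2N)$ balls are connected to $\mathfrak g$.

Fix a class. Explore the component of $\mathfrak g$ one vertex at a time, examining edges incident to vertices already reached. When the exploration first reaches a ball $B_r(x)$ of the class, also reveal $\xi$ on all edges of $F$ with both endpoints in that ball. None of these edges has been examined before.

With conditional probability at least $q$, they are all open. In that case $x\leftrightarrow\mathfrak g$, and hence $o\leftrightarrow\mathfrak g$. So the probability of reaching at least $n/(2N)$ balls of the class while $o\not\leftrightarrow\mathfrak g$ is at most $(1-q)^{n/(2N)}$. Since $\mathbf W^{\{o\}}$ has total mass at most $1$, Case 4 has mass at most $N(1-q)^{n/(2N)}$.

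Add the four bounds and let $\Lambda\uparrow V$. By (16),
$$m(\beta,h_1)\le m_o(\beta,h_1)\le m_o(\beta,h)+\varepsilon=2\varepsilon,$$
a contradiction. ∎

## 7. Proofs of the main theorems

Put $\omega(h)=\sup_{\beta_0\le\beta<\beta_c}m(\beta,h)$. Applying (2) between $\beta_c-t$ and $\beta_c$ for small $t$, and then (4), gives
$$m_x(\beta_c,h)\le\kappa\,\omega(2h)\qquad(h>0).\tag{17}$$

**Proof of Theorem 1.** Corollary 6 gives $\beta_c<\infty$. By (17), it suffices to show that $\omega(h)\to0$ as $h\to0$.

If $\iota>0$, this is Proposition 11. If $\iota=0$, let $f$ be any finitely supported probability vector. Its support has finite diameter in $E_a$ for small enough $a$. Proposition 9 gives
$$\limsup_{h\to0}\omega(h)^4\le C\,\mathcal G(f),$$
with $C$ independent of $a$ and $f$. Now apply (6). ∎

**Proof of Theorem 3.** (a) Decreasing $a$ if necessary, assume $a\le a_0$. By (5), $\mathcal G$ is at most $1/a$ times the Green form of the graph $E_a$. Apply Proposition 9 to the uniform vector on a ball of radius $r$ in $E_a$. By (7),
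$$\omega(h)^4\le C\big(r^{-1}+r(h+\iota)^{1/12}\big).$$
Optimizing over integers $r\ge1$ gives
$$\omega(h)\le C(h+\iota)^{1/96}.\tag{18}$$
So far we have not used amenability. When $\iota=0$, (17) and (18) prove the claim at $\beta_c$. It extends to $\beta<\beta_c$ by monotonicity, and to $\beta>\beta_c$ by (2).

(b) Summability gives $J(\partial\Lambda_n)=o(|\Lambda_n|)$, so $\iota=0$. The support of $J$ contains a finite generating set of $\mathbb Z^d$. Hence some $E_a$ is connected and transient, and $\mathcal E$ dominates a positive multiple of the nearest-neighbour Dirichlet form. For $f$ uniform on $\Lambda_n$, this gives $\mathcal G(f)\le Cn^{2-d}$. By Theorem 1, inequality (8) holds at $\beta_c$. For $n\ge2$, take $s^4=n^{2-d}$. ∎

**Proof of Theorem 4.** We may assume that all $G_n$ have the same degree $D$ as $G$. For transient transitive graphs of degree $D$ we have $\kappa=a=1$, $\ell=0$ and $|J|=D$. By Section 2, both $\beta_1=8g(o,o)$ and the constant in (7) are bounded in terms of $D$. So (18) holds with $C=C(D)$.

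Given $\varepsilon\in(0,1/2)$, choose $\iota_0>0$ with $C(2\iota_0)^{1/96}\le2\varepsilon$. Use (18) when $\iota\le\iota_0$, and Proposition 11 when $\iota>\iota_0$. This yields $h=h(\varepsilon,D)>0$ such that, on every transient transitive graph of degree $D$,
$$m(\beta,h)\le2\varepsilon\qquad\text{for all }\beta<\beta_c.\tag{19}$$

*Upper bound.* Let $B_R$ and $S_k$ be the balls and spheres about a vertex $o$ of $G$. For $h>0$ and $1\le k\le R$, the Griffiths and GHS inequalities give
$$m^G(\beta,h)\le\langle\sigma_o\rangle_{B_R,\,h+\beta D\mathbf 1_{S_k}}\le\langle\sigma_o\rangle_{B_R,h}+\beta D\sum_{x\in S_k}\langle\sigma_o;\sigma_x\rangle_{B_R,h}.$$
By concavity, $\sum_x\langle\sigma_o;\sigma_x\rangle_{B_R,h}=\partial_h\langle\sigma_o\rangle_{B_R,h}\le1/h$. Averaging over $k$,
$$\langle\sigma_o\rangle_{B_R,h}\ge m^G(\beta,h)-\frac{\beta D}{hR}.\tag{20}$$

Now let $\beta>\beta_c(G)$. Put $\varepsilon=m^G(\beta,0)/4$ and $h=h(\varepsilon,D)$, and choose $R$ with $\beta D/(hR)\le\varepsilon$. For large $n$, the graph $G_n$ contains a copy of $B_R$, so
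$$m^{G_n}(\beta,h)\ge\langle\sigma_o\rangle_{B_R,h}\ge3\varepsilon.$$
By (19), $\beta_c(G_n)\le\beta$. Hence $\limsup\beta_c(G_n)\le\beta_c(G)$.

*Lower bound.* Duminil-Copin and Tassion [DT] proved that on a transitive graph, $\beta_c$ is the supremum of those $\beta$ for which some finite set $S\ni o$ satisfies
$$\tanh\beta\sum_{x\in S,\ y\notin S,\ y\sim x}\langle\sigma_o\sigma_x\rangle_{S,0}<1.$$
They define the magnetization using free boundary conditions and $h\downarrow0$; by (20), this gives the same $\beta_c$. The condition depends only on a finite ball, so it transfers from $G$ to $G_n$ for large $n$. Hence $\liminf\beta_c(G_n)\ge\beta_c(G)$. ∎
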